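# Smooth symmetries of ample curves and the monodromy of symplectic Lefschetz pencils

Claude

*Autonomous unpublished manuscript*

**Abstract.** A root of the adjoint bundle gives an ample curve $C$ in a simply connected projective surface $X$ an $r$-spin structure. We prove that every diffeomorphism of the oriented pair $(X,C)$ preserves this structure. This determines the smoothly extendable mapping classes of plane curves, and of sufficiently ample curves in general. We also prove that every simply connected closed symplectic 4-manifold has Lefschetz pencils whose monodromy group is exactly an $r$-spin mapping class group. These results answer two questions of Banerjee and Salter.

## 1. Introduction

Let $C$ be a closed connected oriented surface in an oriented 4-manifold $X$. The *extendable group* $\mathcal E(X,C)\le \mathrm{Mod}(C)$ consists of the mapping classes induced by orientation-preserving diffeomorphisms of $X$ that preserve $C$ and its orientation.

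Suppose that $X$ is closed and symplectic with $H_1(X;\mathbb Z)=0$, and that $C$ is symplectic of genus at least 2. Let $r$ be the divisibility of $K_X+[C]$ in $H^2(X;\mathbb Z)$. The $r$-th root of this adjoint class induces an $r$-spin structure $\phi_C$ on $C$ (see §2). Write $\mathrm{Mod}(C)[\phi_C]$ for its stabilizer.

### Previous results

Crétois and Lang [CL] studied linear systems on toric surfaces by the following scheme. A root of the adjoint bundle bounds the monodromy from above. The bound is attained because the stabilizer is generated by *admissible twists*, which can be realized geometrically. They proved the generation statement for $r=2$.

Salter [S2] and Calderon–Salter [CS1] obtained monodromy $\mathrm{Mod}(C)[\phi_C]$ for all non-hyperelliptic ample systems of genus at least 5 on smooth toric surfaces. Banerjee and Salter [BS] obtained it on every simply connected projective surface, for line bundles $L_1\otimes L_2$ with $L_1$ 6-jet ample and $L_2$ very ample. They asked two further questions.

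1. Does every *smooth* symmetry of $(X,C)$ preserve $\phi_C$?
2. Does every simply connected closed *symplectic* 4-manifold have a Lefschetz pencil with monodromy group $\mathrm{Mod}(C)[\phi_C]$?

For the first question, the known obstruction was Rokhlin's quadratic form, which detects only $\phi_C$ mod 2. For plane curves, $\mathcal E$ was known up to degree 5 [H, S1]. Lehman and Lewis [LL] recently showed that Rokhlin's form is the only obstruction to extension by *homeomorphisms*, for plane curves and for the curves of [BS]. They record that smooth flexibility of plane curves of degree at least 6 is open.

### New results

**Theorem A.** *Let $(X,\omega)$ be a closed symplectic 4-manifold with $H_1(X;\mathbb Z)=0$. Let $C$ be a connected symplectic surface of genus at least 2 with $C\cdot C>0$. If a diffeomorphism $f$ of $X$ satisfies $f(C)=C$ and $f^*[\omega]=[\omega]$, then $f|_C$ preserves $\phi_C$. In particular, if $[C]$ is dual to a positive multiple of $[\omega]$, then $\mathcal E(X,C)\le\mathrm{Mod}(C)[\phi_C]$.*

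**Corollary B.** *Let $C\subset X$ be a smooth plane curve of degree $d\ge5$, or a smooth member of any of the linear systems of [CS1] or [BS] described above. Then*
$$\mathcal E(X,C)=\mathrm{Mod}(C)[\phi_C].$$
*For plane curves $r=d-3$. For every $d\geq 6$, some Dehn twist on $C$ extends to a homeomorphism of $\mathbb{CP}^2$ but to no diffeomorphism.*

An *$\omega$-pencil* is a Lefschetz pencil with distinct critical values whose fibres are symplectic and dual to a positive multiple of $[\omega]$. We also require $\omega$ to tame the complex charts at its base points and critical points.

**Theorem C.** *Let $(X,\omega)$ be a simply connected closed symplectic 4-manifold. Suppose it has an $\omega$-pencil with fibre $C$ of genus $g$ and with $n\ge5$ base points. For every $d\ge3$ with $(d-1)n\ge2g$, there is an $\omega$-pencil with fibre $\Sigma$ in the class $d[C]$ whose monodromy group is*
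$$\Gamma=\mathrm{Mod}(\Sigma)[\phi_\Sigma]=\mathcal E(X,\Sigma).$$
*Its vanishing cycles, over all vanishing paths, are exactly the nonseparating curves $c$ with $\phi_\Sigma(c)=0$.*

After perturbing and rescaling, $[\omega]$ is integral. Donaldson [D] then provides $\omega$-pencils in the class $k[\omega]$ for all large $k$. Since $2g-2=n+K_X\cdot C$ and $n=k^2[\omega]^2$, Theorem C applies for all large $k$ and all $d\geq3$. Both questions therefore have the answer yes. We do not claim that our pencils are isotopic to Donaldson's pencils of degree $kd$.

Baykur asked which symplectic 4-manifolds have a pencil whose monodromy is the full mapping class group. They must be simply connected, and [BS] treats projective surfaces.

**Corollary D.** *Every simply connected closed symplectic 4-manifold with $b_2\ge2$ and $K_X\ne0$ has a Lefschetz pencil with monodromy group $\mathrm{Mod}(\Sigma)$.*

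The proof of Theorem C follows the Crétois–Lang scheme, with no linear system on $X$ available. We replace it by a linear system on the normal bundle of one fibre, in the spirit of the degree doubling of Smith and Auroux–Katzarkov [AK]. The idea of moving vanishing cycles by simple braids comes from [BS].

## 2. Spin structures

For a plane bundle $V$, let $V^\times$ be the complement of the zero section. An *$s$-spin structure* on a closed surface $\Sigma$ is a class $\phi\in H^1(T\Sigma^\times;\mathbb Z/s)$ with value 1 on the fibre. Its value on the tangent lift of an oriented simple closed curve $c$ is the *winding number* $\phi(c)$.

Such structures exist when $s$ divides $\chi(\Sigma)$, and they form a torsor over $H^1(\Sigma;\mathbb Z/s)$. A framing of a surface with boundary similarly gives winding numbers to curves and arcs. In both cases,
$$\phi(T_c(x))=\phi(x)+\langle x,c\rangle\phi(c).\tag{1}$$
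A curve is *admissible* if it is nonseparating and has winding number 0.

For $C\subset X$ as in §1, choose an $\omega$-tame almost complex structure preserving $TC$. The dual adjoint bundle
$$\mathcal L=\Lambda^2_{\mathbb C}TX\otimes\mathcal O(-C)$$
restricts canonically to $TC$ on $C$. Its Euler class vanishes mod $r$, and $H^1(X;\mathbb Z/r)=0$. By the Gysin sequence, there is a **unique** class in $H^1(\mathcal L^\times;\mathbb Z/r)$ with value 1 on the fibre. We define $\phi_C$ as its restriction to $TC^\times$. The space of choices is connected, so $\phi_C$ does not depend on them.

For a simply connected projective surface, $\mathrm{Pic}(X)$ is primitive in $H^2(X;\mathbb Z)$. Hence $\phi_C$ is the structure defined by the maximal holomorphic root of $K_X\otimes\mathcal O(C)$.

We quote three results. In the first two, $\Sigma$ is closed of genus at least 5.

**(F1)** The group $\mathrm{Mod}(\Sigma)[\phi]$ is generated by the twists about admissible curves [CS1]. It acts transitively on these curves, by the change-of-coordinates principle of [S2].

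**(F2)** [CS1, Theorem C(3)] Let $\psi$ be a $|\chi(\Sigma)|$-spin structure, and let $v_i$ be nonseparating curves. Let $s$ be the greatest common divisor of $\chi(\Sigma)$ and the $\psi(v_i)$. Then $\mathrm{Mod}(\Sigma)[\psi]$ and the $T_{v_i}$ generate $\mathrm{Mod}(\Sigma)[\psi\bmod s]$.

**(F3)** [CS2, Theorem B] Let $(S,\phi)$ be a framed surface with boundary. Suppose a sequence of curves of winding number 0 is an *assemblage*, which means the following.

* The curves of an initial segment pairwise meet at most once. Their intersection graph is a tree containing $E_6$, and their regular neighbourhood has genus at least 5.
* Each later curve meets the surface built so far in a single arc, and a 1-handle is added along the rest of that curve.
* The final surface is $S$.

Then the twists about these curves generate $\mathrm{Mod}(S)[\phi]$, the stabilizer of the framing up to homotopy relative to $\partial S$.

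## 3. Proofs of Theorem A and Corollary B

Let $W$ be a compact connected oriented 4-manifold with an oriented positive contact structure $\xi$ on its boundary. Let $\mathrm{Spin}^c(W,\xi)$ be the set of isomorphism classes of spin$^c$ structures on $W$ *together with* a boundary identification with the structure defined by $\xi$. It is a torsor over $H^2(W,\partial W;\mathbb Z)$. A symplectic form $\omega$ with $\omega|_\xi>0$ determines an element $\mathfrak s_\omega$.

Kronheimer and Mrowka [KM, Theorem 1.1] define an invariant $SW:\mathrm{Spin}^c(W,\xi)\to\mathbb Z$ of $(W,\xi)$, up to sign, with two properties. First, $SW(\mathfrak s_\omega)=\pm1$. Second, if $SW(\mathfrak s)\neq0$, then $[\omega]\cdot(\mathfrak s-\mathfrak s_\omega)\ge0$, with equality only if $\mathfrak s=\mathfrak s_\omega$.

Apply this to two such forms $\omega,\omega'$, in both orders. We obtain
$$[\omega]=[\omega']\in H^2(W;\mathbb R)\ \Longrightarrow\ \mathfrak s_\omega=\mathfrak s_{\omega'}\ \text{ in }\mathrm{Spin}^c(W,\xi).\tag{2}$$

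**Proof of Theorem A.** Since $f^*[\omega]=[\omega]$, the map $f$ preserves the orientations of $X$ and $C$.

*The contact boundary.* Let $\pi:N\to C$ be the symplectic normal bundle, with a compatible Hermitian structure. Since $\deg N>0$, it has a unitary connection whose connection form satisfies $d\alpha=-\pi^*\Omega$ for a positive area form $\Omega$.

Identify a neighbourhood of the zero section with a neighbourhood of $C$. On it, let $J$ be the sum of the fibre complex structure and the horizontal lift of a complex structure on $C$. It is tame on a small closed disc bundle $\nu$. Extend it to a tame $J$ on $X$.

Put $W=X\setminus\operatorname{int}\nu$ and $Y=\partial W$. The horizontal distribution $\xi=\ker\alpha\cong\pi^*TC$ is a negative contact structure on $\partial\nu$, hence a positive one on $Y$. It is $J$-complex, so $\omega|_\xi>0$.

*Normalizing $f$.* We may isotope $f$ through diffeomorphisms preserving $C$. By uniqueness of tubular neighbourhoods, we may assume that $f|_\nu$ is a unitary bundle map covering $f_0=f|_C$. Isotopies of $C$ lift horizontally to $\nu$ and extend to $X$. So by Moser's theorem we may also assume $f_0^*\Omega=\Omega$. Then $f^*\alpha=\alpha+\pi^*\beta$ with $\beta$ closed.

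Define a vector field $v$ by $\iota_v\Omega=\beta$, and let $\Phi_t$ be the flow of its horizontal lift. This flow preserves $\pi^*\beta$, and $\Phi_t^*\alpha=\alpha-t\pi^*\beta$. Extend it to $X$ and replace $f$ by $f\circ\Phi_1$. Now $f^*\alpha=\alpha$, so $f$ preserves $W$ and the oriented contact structure $\xi$.

*Lifting $f$ to $\mathcal L$.* By (2), applied to $\omega$ and $f^*\omega$, we have $f^*\mathfrak s_\omega=\mathfrak s_\omega$ in $\mathrm{Spin}^c(W,\xi)$.

The determinant bundle of $\mathfrak s_\omega$ is $\Lambda=\Lambda^2_{\mathbb C}TW$. Up to homotopy, its boundary identification is
$$j:\xi\to\Lambda|_Y,\qquad w\mapsto y\wedge w,$$
where $y$ is the radial vector field of $N$. Taking determinants, we get an automorphism of the oriented plane bundle $\Lambda$ that covers $f|_W$ and equals $j\circ df\circ j^{-1}$ over $Y$.

Over $\nu$ we have $\Lambda^2_{\mathbb C}TX=\pi^*N\otimes\pi^*TC$. The bundle $\mathcal O(C)$ is $\pi^*N$ over $\nu$ and is trivial over $W$, the gluing being given by the tautological section $y$. Thus $\mathcal L$ is obtained by gluing $\pi^*TC$ over $\nu$ to $\Lambda$ over $W$, using exactly $j$.

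Under $\xi\cong\pi^*TC$, the map $df|_\xi$ is $df_0$. Our automorphism of $\Lambda$ therefore extends over $\nu$ by $(f,df_0)$. The result is an automorphism of the oriented plane bundle $\mathcal L$ that covers $f$ and equals $df_0$ on $\mathcal L|_C=TC$. It preserves the unique class in $H^1(\mathcal L^\times;\mathbb Z/r)$ with value 1 on the fibre. Hence $f_0$ preserves $\phi_C$.

For the last assertion, a diffeomorphism of the oriented pair $(X,C)$ fixes the Poincaré dual of $[C]$. ∎

**Proof of Corollary B.** By isotopy extension, $\mathcal E(X,C)$ contains the monodromy group of the linear system. That group is $\mathrm{Mod}(C)[\phi_C]$ by [CS1, BS]. Theorem A, with a Kähler form dual to $[C]$, gives the reverse inclusion.

For a plane curve of degree $d\ge6$, we have $r\ge3$. Choose a nonseparating curve $c$ with $\phi_C(c)=\pm2$, for instance one that cobounds a genus-one subsurface with an admissible curve. By (1), $T_c$ does not preserve $\phi_C$. When $r$ is even it does preserve $\phi_C$ mod 2, and hence Rokhlin's form. So it extends to a homeomorphism by [LL]. ∎

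## 4. Surface braids

Let $C$ be a closed oriented surface. Let $B=\{q_1,\dots,q_n\}$, with $n\ge5$, lie in the interior of a disc $\Delta\subset C$.

Write $\mathrm{Br}$ for the braid group of $(C,B)$, and $\mathrm{Br}(\Delta)$ for the subgroup of braids in $\Delta$. Let $\mathrm{Push}:\mathrm{Br}\to\mathrm{Mod}(C,B)$ be the point-pushing homomorphism. The group $\mathrm{SB}$ of *simple braids* is the kernel of the map $\mathrm{Br}\to H_1(C;\mathbb Z)$ that adds the strands.

An *arc* of $(C,B)$ is an embedded path that joins two distinct points of $B$ and otherwise avoids $B$. An arc $e$ has a half twist $\sigma_e\in \mathrm{SB}$. Picture the $q_i$ in convex position in $\Delta$, with straight arcs $e_{ij}$. The full twists $\tau_{ij}=\sigma_{e_{ij}}^2$ generate the pure braids in $\Delta$.

**Lemma 1.** *Suppose a braid is supported in a disc containing at most four points of $B$. Then each of its conjugates in $\mathrm{Br}$ is a conjugate by an element of $\mathrm{SB}$. Also, $\mathrm{SB}$ acts transitively on isotopy classes of arcs.*

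*Proof.* A point of $B$ outside the disc can be pushed along a loop in any homology class while avoiding the disc. Such pushes commute with the given braid, so they can be used to correct the homology class of a conjugating element. The same correction applies to arcs, on which $\mathrm{Br}$ is transitive. ∎

The next lemma is how simple connectivity will be used. Its mechanism resembles the quotients of braid groups studied by Moishezon and Teicher.

**Lemma 2.** *Let $c_1,\dots,c_k\subset C\setminus B$ be simple closed curves that normally generate $\pi_1(C)$. Suppose each $c_i$ is crossed exactly once by an arc $e_i$. Let $P$ be a normal subgroup of $\mathrm{SB}$ that consists of pure braids and contains*

* *(a) all commutators $[\tau_{ij},\tau_{i'j'}]$, and the element $\tau_{12}\tau_{34}\tau_{13}^{-1}\tau_{24}^{-1}$;*
* *(b) the elements $\sigma_{T_{c_i}(e_i)}\sigma_{e_i}^{-1}$.*

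*Then $\mathrm{SB}=\mathrm{Br}(\Delta)\cdot P$.*

*Proof.* Put $G=\pi_1(C)$, based in $\Delta$. Recording the strands separately gives a surjection $\theta:\mathrm{Br}\to G^n\rtimes S_n$. Its kernel $R$ is normally generated in the pure braid group by the $\tau_{ij}$, because these are meridians of the diagonals in $C^n$. We have $\theta(\mathrm{Br}(\Delta))=S_n$ and $\theta(\mathrm{SB})=\Pi\rtimes S_n$, where
$$\Pi=\Big\{(\gamma_1,\dots,\gamma_n):\ \sum[\gamma_i]=0\in H_1(C)\Big\}.$$

*Claim 1: $\theta(P)=\Pi$.* The image of an element (b) has one coordinate conjugate to $c_i$, one conjugate to $c_i^{-1}$, and all others trivial. Elements of $\Pi$ can conjugate these two coordinates independently. So $\theta(P)$ contains all permutations of $(\gamma,\gamma^{-1},1,\dots,1)$, for every conjugate $\gamma$ of every $c_i$.

Taking the commutator with $(\delta,1,\delta^{-1},1,\dots,1)\in\Pi$ gives $([\gamma,\delta],1,\dots,1)$. The elements $\gamma$ generate $G$, so $\theta(P)\supset[G,G]^n$. Modulo $[G,G]^n$, the elements already found generate $\Pi$. This proves the claim, and hence
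$$\mathrm{SB}=\mathrm{Br}(\Delta)\cdot R\cdot P.\tag{3}$$

*Claim 2: the image of $R$ in $\mathrm{SB}/P$ is abelian.* Let $P_0\le R$ be the normal closure in $\mathrm{Br}$ of the elements (a). By Lemma 1, $P_0\le P$.

Let $U_j$ be the group of braids that move only $q_j$. It is the kernel of forgetting the $j$-th strand, so it is normal in the pure braid group. For $j\ge3$, van Kampen's theorem shows that $U_j$ is generated by pushes along loops in $\Delta$ and along loops avoiding $e_{12}$. The first kind commute with $\tau_{12}$ modulo $P_0$, and the second kind commute with it exactly. So $\tau_{12}$ centralizes $U_3\cdots U_n$ modulo $P_0$.

The subgroup $P_0U_3\cdots U_n$ is normal in the pure braid group. It contains every $\tau_{ij}$ with $j\ge3$, and it contains $\tau_{12}$ by the last element in (a). Hence it contains $R$. So $\tau_{12}$ is central in $R/P_0$, as are all its conjugates under $\mathrm{Br}$. These conjugates generate $R$, which proves the claim.

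By Lemma 1, $R$ is generated by the $\mathrm{SB}$-conjugates of $\tau_{12}$. By (3) and Claim 2, each of them agrees modulo $P$ with a $\mathrm{Br}(\Delta)$-conjugate of $\tau_{12}$. Thus $R\subset\mathrm{Br}(\Delta)P$, and (3) finishes the proof. ∎

The following fact goes back to Dolgachev–Libgober and Shimada; see [Sh]. We include a proof in the range that we need.

**Lemma 3.** *Let $L$ be a line bundle of degree $m\ge\max(2g+1,5)$ on a closed Riemann surface $C$ of genus $g$. Every simple braid on $m$ strands is traced by the zeros of a loop of holomorphic sections of $L$ with simple zeros.*

*Proof.* The map $\mathrm{Sym}^mC\to\mathrm{Pic}^mC$ is a projective bundle. Its restriction to reduced divisors is smooth and surjective, with connected fibres. For such a morphism, the fundamental group of a general fibre surjects onto the kernel of the map on fundamental groups [N, Lemma 1.5]. Here that kernel is $\mathrm{SB}$.

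Our $L$ is very ample, so a general line $\ell\subset|L|$ meets the discriminant of $\mathrm{Sym}^mC$ transversely at smooth points. So does a nearby line $\ell'$ in a general nearby fibre $|L'|$. By Zariski's theorem on transverse lines, loops in $\ell'$ realize all of $\mathrm{SB}$. Deforming $\ell'$ to $\ell$ shows the same for $\ell$. Finally, loops of divisors in $|L|$ lift to loops of sections. ∎

## 5. Multiplying the degree of a pencil

Assume the hypotheses of Theorem C, and let $u:X\setminus B\to\mathbb{CP}^1$ be the given pencil. Arrange that $0$ and $\infty$ are regular values, and that $C$ is the fibre over $\infty$.

Any $\omega$-pencil is $J$-holomorphic for some tame $J$ that is standard near the base points and critical points. To see this, fix complex structures on the fibres extending those of the charts. At a regular point, the tame $J$ that induce them and make $du$ complex linear form a nonempty convex set, so a partition of unity applies.

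Give $C$ the complex structure induced by such a $J$. Let $N=\mathcal O_C(B)$, and let $b$ be a holomorphic section vanishing at $B$.

Near a base point we have $u=z_1/z_2$. Choose a tubular projection $\pi$ onto $C$ that equals $z_1$ in these charts and whose fibres have $J$-complex tangent planes along $C$. The map $y=(b\circ\pi)/u$ extends smoothly over $B$, where it is $z_2$. It identifies a neighbourhood of $C$ with a neighbourhood of the zero section of $N$, and its differential is complex linear along $C$.

Rescale a metric on $N$, and then rescale $u$ and $b$ together. We may then assume:

* $\{|y|<3\}\subset N$ is a neighbourhood of $C$ in $X$, on which $u=b/y$ and $\omega$ tames the complex structure of $N$;
* $|u|<1/2$ outside $\{|y|<1\}$.

The fibre $u=1$ is the graph $y=b$, which we identify with $C$. Take a distinguished system of vanishing paths in $\mathbb C\setminus\{0\}$ starting at 1. Let $c_1,\dots,c_k\subset C\setminus B$ be the vanishing cycles, with thimbles in $X\setminus C$. Since $\pi_1(X)=1$, they normally generate $\pi_1(C)$.

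Each $c_i$ is crossed exactly once by an arc $e_i$ of $(C,B)$. This is clear if $c_i$ is nonseparating. If it separates, both components of the singular fibre have positive area. They therefore both meet $C$, so both contain base points.

Choose small disjoint discs $D_i$ around the points $q_i\in B$, avoiding all the $c_j$. Put $C^\circ=C\setminus\bigcup\operatorname{int}D_i$. For $a\in H^0(C,N^d)$ close to $b^d$ and with simple zeros, consider the cyclic cover
$$p:\Sigma=\{y^d=a\}\longrightarrow C .$$
Its branch set $Z$ has $m=dn$ points, $d$ in each $D_i$. Over $C^\circ$ it consists of $d$ disjoint sheets. Sheet $j$, for $0\le j<d$, lies near $y=e^{2\pi ij/d}b$. A *double arc* is a simple closed curve in $\Sigma$ formed by two distinct lifts of an arc of $(C,Z)$.

**Proposition 4.** *There is an $\omega$-pencil with fibre class $d[C]$, all of whose vanishing cycles are nonseparating, with the following property. Under a suitable identification of its fibre with $\Sigma$, its monodromy group $\Gamma$ contains:*

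1. *all lifts of the mapping classes of $(C,Z)$ given by simple braids, including the deck transformations;*
2. *the twist about every double arc;*
3. *the twist about the lift of each $c_i$ to sheet 0.*

*Proof.* **The local linear system.** Let $\mathcal A$ be the affine space of polynomials
$$y^d+a_1y^{d-1}+\dots+a_d,\qquad a_1\in\mathbb C b,\quad a_j\in H^0(C,N^j)\ \ (j\ge2).$$
Each defines a compact curve in $N$. Let $\mathcal A^\circ$ be the locus where this curve is smooth.

By our numerical hypotheses, $N^d$ is very ample and $N^{d-1}$ is base point free. So the linear span of $\mathcal A$ embeds the total space $N$ in a projective space. The discriminant $\mathcal A\setminus\mathcal A^\circ$ is irreducible, being the image of an open subset of the conormal variety.

A general line in $\mathcal A$ can be written $\{F-tQ\}$ with $Q=by^{d-1}+\cdots$. By Bertini's theorem and biduality, $Q/F$ is a Lefschetz pencil on $N$, with finitely many base points and critical points and with distinct critical values. By Zariski's theorem, loops in this line generate $\pi_1(\mathcal A^\circ)$.

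**Gluing.** Put $F_\epsilon(y)=\epsilon^dF(y/\epsilon)$ and $Q_\epsilon(y)=\epsilon^{d-1}Q(y/\epsilon)$. As $\epsilon\to0$, we have $F_\epsilon\to y^d$ and $Q_\epsilon\to by^{d-1}$. Choose a cutoff function $\rho$ on $X$ that equals 1 near $\{|y|\le1\}$ and is supported in $\{|y|<2\}$. Define
$$u_\epsilon=\rho\,Q_\epsilon/F_\epsilon+(1-\rho)u .$$
Then $u_\epsilon\to u$ smoothly on compact subsets of $X\setminus C$. For small $\epsilon$ there are three regions.

* On $\{|y|\le1\}$, the map $u_\epsilon$ is the rescaled holomorphic pencil. All base points and critical points of that pencil have $|y|=O(\epsilon)$.
* On $\{1\le|y|\le2\}$, it is a submersion with symplectic fibres, because $u$ is.
* Elsewhere it equals $u$.

Each new critical value is $0$, or is $\infty$, or tends to $\infty$ as $\epsilon\to0$. So the new critical values differ from the old ones.

The fibres $u_\epsilon=1/t$ with $|t|\le1$ are exactly the curves $F_\epsilon-tQ_\epsilon=0$, which have class $d[C]$. Thus $u_\epsilon$ is an $\omega$-pencil. All singular members of this rescaled line occur at $t=O(\epsilon)$. Therefore $\Gamma$, based at the fibre $F_\epsilon-Q_\epsilon=0$, contains the whole monodromy group of $\mathcal A^\circ$.

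**Proof of 3.** The old thimbles are compact in $X\setminus C$, so they persist for $u_\epsilon$. The polynomial $F_\epsilon-Q_\epsilon$ is close to $(y-b)y^{d-1}$. The perturbed thimbles end, up to isotopy, on the lifts of the $c_i$ to its branch near $y=b$.

Along the segment
$$(1-t)(y-b)y^{d-1}+t(y^d-b^d),\qquad 0\le t\le1,$$
the root $y=b$ is simple over $C^\circ$, since the $y$-derivative there is $(1-t+td)b^{d-1}$. In a thin convex neighbourhood $\mathcal N\subset\mathcal A$ of this segment, every polynomial therefore has a distinguished branch over $C^\circ$, varying continuously.

The set $\mathcal N\cap\mathcal A^\circ$ is connected. Choose a path in it from $F_\epsilon-Q_\epsilon$ to $y^d-a$, and use it to identify the fibre with $\Sigma$. The distinguished branch goes to sheet 0, which proves 3.

**Proof of 1.** Apply Lemma 3 to $N^d$. The monodromy of a loop $y^d=a_t$ is a lift of the braid traced by the zeros of $a_t$. The loop $a_t=e^{2\pi it}a$ gives a generator of the deck group.

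**Proof of 2.** The sections with simple zeros form a connected set. By part 1 and Lemma 1, it is enough to treat one such section and one arc, with all pairs of its lifts.

Choose $a_0\in H^0(N^d)$ with one double zero, lying outside $B$, and with all other zeros simple. Near the double zero, trivialize $N$ by $b$ and choose a coordinate $x$ with $a_0=x^2$. The family $y^d+\sum_{j\ge2}t_jb^jy^{d-j}-a_0$ lies in $\mathcal A$, and locally it reads
$$x^2=y^d+t_2y^{d-2}+\dots+t_d .$$
This is the versal deformation of the $A_{d-1}$ singularity. Its monodromy contains the twist about the preimage of every arc joining two roots of the right-hand side.

Take the member $x^2=y^d+\delta$ with $\delta>0$ small, and the arc $e=[-\sqrt\delta,\sqrt\delta]$ in the $x$-line. The $d$ lifts of $e$ are the preimages of the $d$ radial segments from $0$ to the roots of $y^d+\delta$. Any two of these segments form an arc joining two roots. This proves 2.

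**The vanishing cycles are nonseparating.** We may take $e_i$ to meet $C^\circ$ in a single arc. Adjust its ends inside the discs to get an arc of $(C,Z)$. Its double through sheets 0 and 1 meets the lift of $c_i$ to sheet 0 exactly once. So the vanishing cycles of the old critical points are nonseparating.

The twists from the new critical points generate the monodromy of $\mathcal A^\circ$. They are mutually conjugate, because the discriminant is irreducible. If their curves were separating, this group would act trivially on homology. But it contains the twists of the $A_{d-1}$ chain above, whose curves are nonseparating since $d\geq3$. ∎

## 6. Proofs of Theorem C and Corollary D

We use the pencil of Proposition 4. Choose a disc $\Delta\subset C$ containing all the $D_i$ in its interior, and put $S=p^{-1}(\Delta)$.

### Step 1. $\Gamma$ contains a framed mapping class group of $S$

Choose a holomorphic coordinate $x$ on $\Delta$ and trivialize $N$ there. The form $dx/y^{d-1}$ has no zeros or poles on $S$, so it defines a framing $\eta$.

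Every double arc in $S$ has winding number 0. Indeed, its two halves differ by a deck transformation $y\mapsto e^{i\vartheta}y$ with $0<\vartheta<2\pi$. This multiplies the form by a constant, so the contributions of the two halves cancel. The turning angles at the two corners are $\vartheta-\pi$ and $\pi-\vartheta$, which also cancel.

We now build an assemblage of double arcs. Join a point $o\in\Delta\setminus Z$ to the branch points $z_1,\dots,z_m$ by a star whose legs occur in this cyclic order. Note that $m\ge15$. The preimage of the star is a spine of $S$. It is the complete bipartite graph on the $z_k$ and the lifts $o_1,\dots,o_d$ of $o$. The 4-cycle $v(k,l;i,j)=z_ko_iz_lo_j$ is a double arc.

Start with the eleven curves
$$v(k,k+1;1,2)\quad(1\le k\le10),\qquad v(5,12;2,3).$$
The first ten form a chain, whose neighbourhood has genus 5.

The last curve shares the edge $o_2z_5$ with $v(4,5;1,2)$ and with $v(5,6;1,2)$. At $z_5$ it leaves on the same side of both, while at $o_2$ it leaves between them. It therefore crosses exactly one of them, once. It can be made disjoint from the other chain curves, since its edges at $o_2$ are unlinked from theirs. So the intersection graph is a tree containing $E_6$.

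Now add, in order,
$$v(1,k;1,2)\ \ (k\ge12),\qquad v(5,k;2,3)\ \ (k\ne5,12),\qquad v(1,k;1,j)\ \ (j\ge4,\ k\ge2).$$
Each of these cycles meets the subgraph built so far in a single path, and together they exhaust the spine. We have an assemblage on $S$. By (F3) and Proposition 4(2), $\Gamma$ contains the image of $\mathrm{Mod}(S)[\eta]$. In particular, $\Sigma$ has genus at least 5.

### Step 2. Braiding on a single sheet

Let $\iota:\mathrm{Mod}(C^\circ)\to\mathrm{Mod}(\Sigma)$ be extension by the identity from sheet 0. Let $H\le\mathrm{Mod}(C,B)$ be the image of $\iota^{-1}(\Gamma)$ under capping with the marked discs $D_i$. Define
$$P=\{\beta\in\mathrm{SB}:\ \beta\text{ is pure and }\mathrm{Push}(\beta)\in H\}.$$
We verify the hypotheses of Lemma 2.

*Normality.* Let $\beta\in\mathrm{SB}$. Represent $\mathrm{Push}(\beta)$ by the end $h$ of an isotopy of $C$ tracing $\beta$, chosen so that $h$ permutes the $D_i$ and preserves $Z$. The braid traced by $Z$ has homology class $d[\beta]=0$.

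By Proposition 4(1), $\Gamma$ contains a lift $\tilde h$ of $h$ preserving sheet 0. We have $\tilde h\,\iota(f)\,\tilde h^{-1}=\iota(hfh^{-1})$. So $\mathrm{Push}(\mathrm{SB})$ normalizes $H$, and $P$ is normal in $\mathrm{SB}$.

*The elements (a).* Let $\gamma_{ij}$ be the counterclockwise curve in sheet 0 that encloses $D_i$ and $D_j$ along $e_{ij}$. Its twist caps off to $\mathrm{Push}(\tau_{ij})$.

On sheet 0, the function $y$ winds once around zero along each $\partial D_i$. So all the $\gamma_{ij}$ have the same winding number, namely $1-2(d-1)$. They lie in a planar subsurface, so their mutual algebraic intersection numbers vanish.

By (1), a product of the $T_{\gamma_{ij}}^{\pm1}$ therefore preserves $\eta$ relative to $\partial S$ whenever the corresponding signed sum of the classes $[\gamma_{ij}]$ is zero. Since $[\gamma_{ij}]=[\partial D_i]+[\partial D_j]$, this holds for all the words in (a). By Step 1, these elements lie in $P$.

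*The elements (b).* By Proposition 4(3), $T_{c_i}\in H$. Writing $h=\mathrm{Push}(\sigma_{e_i})$, we get
$$\mathrm{Push}\big(\sigma_{T_{c_i}(e_i)}\sigma_{e_i}^{-1}\big)=T_{c_i}\cdot hT_{c_i}^{-1}h^{-1}\in H.$$

Lemma 2 now gives $\mathrm{SB}=\mathrm{Br}(\Delta)\cdot P$.

### Step 3. Filling the fibre

Choose disjoint proper arcs $\alpha_1,\dots,\alpha_{2g}$ that cut $C\setminus\operatorname{int}\Delta$ into a disc, and let $\alpha$ be one of them. Extend $\alpha$ inside $\Delta$ to an arc $e'$ of $(C,B)$.

By Lemma 1 and Step 2, $e'=\beta_0\beta(e_{12})$ for some $\beta_0\in\mathrm{Br}(\Delta)$ and $\beta\in P$. Then $\beta(e_{12})=\beta_0^{-1}(e')$ also meets $C\setminus\operatorname{int}\Delta$ in exactly $\alpha$. Choose $f\in\iota^{-1}(\Gamma)$ that caps off to $\mathrm{Push}(\beta)$.

Let $v\subset S$ be a double arc that meets sheet 0 in exactly $e_{12}\cap C^\circ$. The twist about $\iota(f)(v)$ lies in $\Gamma$. The map $\iota(f)$ changes only the part of $v$ in sheet 0. Capping forgets only twisting about the $\partial D_i$, which takes place over $\Delta$. So, after an isotopy, $\iota(f)(v)$ leaves $S$ exactly once, along the copy of $\alpha$ in sheet 0.

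Applying deck transformations, we get such a curve for every $\alpha_i$ on every sheet. These $2gd$ curves extend the assemblage of Step 1 to a surface $S^+$, which is $\Sigma$ minus $d$ discs. Extend $\eta$ over each new handle so that the corresponding curve has winding number 0. By (F3), $\Gamma$ contains the image of $\mathrm{Mod}(S^+)[\eta]$.

### Step 4. $\Gamma$ is a spin mapping class group

Extend $\eta$ to a vector field on $\Sigma$ with one singular point in each missing disc. The indices $k_1,\dots,k_d$ sum to $\chi(\Sigma)\neq0$. Winding numbers modulo $s_0=\gcd(k_1,\dots,k_d)$ define an $s_0$-spin structure. Lift it to a $|\chi(\Sigma)|$-spin structure $\psi$.

Let $c$ be $\psi$-admissible, and isotope it into $S^+$. Then $\eta(c)\in s_0\mathbb Z$. Sliding $c$ across the $j$-th disc changes $\eta(c)$ by $\pm k_j$. Both signs are always available, because $c$ is nonseparating. So we can arrange $\eta(c)=0$, and then $T_c\in\Gamma$ by (1) and Step 3.

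Thus $\Gamma$ contains all $\psi$-admissible twists. By (F1), it contains $\mathrm{Mod}(\Sigma)[\psi]$.

The group $\Gamma$ is generated by the twists about a distinguished system of vanishing cycles $v_i$, all of them nonseparating. By (F2),
$$\Gamma=\mathrm{Mod}(\Sigma)[\psi_s],\qquad \psi_s=\psi\bmod s,$$
for an integer $s$ such that $\psi_s(v_i)=0$ for all $i$.

### Step 5. Identifying the spin structure

We first show that $s$ divides $K_X+[\Sigma]$. Blow up the base points to get a Lefschetz fibration $\tilde X\to\mathbb{CP}^1$, with fibre class $\tilde\Sigma$. It is holomorphic for the blow-up of a tame almost complex structure, as in §5.

The complement $X_0$ of a regular fibre retracts onto $\Sigma$ together with the thimbles of the $v_i$. Let $t$ be the coordinate on its base $\mathbb C$. Away from the critical points, contraction with $dt$ identifies $\Lambda^2_{\mathbb C}TX_0$ with the vertical tangent bundle.

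In the local model $t=z_1z_2$, the nowhere zero section $i\,\partial_1\wedge\partial_2$ corresponds to $i(z_2\partial_2-z_1\partial_1)$. This vector field is tangent to the vanishing cycle. So the tangent lift of each $v_i$ extends to a nowhere zero section of $\Lambda^2_{\mathbb C}TX_0$ over its thimble.

Since $\psi_s(v_i)=0$, the class $\psi_s$ extends over $(\Lambda^2_{\mathbb C}TX_0)^\times$. By the Gysin sequence, $K_{\tilde X}$ vanishes mod $s$ on $X_0$. Hence $K_{\tilde X}\equiv\lambda\tilde\Sigma$ mod $s$ for some $\lambda$. Evaluating on an exceptional sphere gives $\lambda\equiv-1$. The class $K_{\tilde X}+\tilde\Sigma$ is the pullback of $K_X+[\Sigma]$. So $s$ divides the divisibility $r$ of $K_X+[\Sigma]$.

By isotopy extension and Theorem A,
$$\Gamma\le\mathcal E(X,\Sigma)\le\mathrm{Mod}(\Sigma)[\phi_\Sigma].$$
By (1), it follows that $\phi_\Sigma(v_i)=0$ for all $i$. The difference between $\psi_s$ and $\phi_\Sigma$ mod $s$ is therefore a class in $H^1(\Sigma;\mathbb Z/s)$ that vanishes on every $v_i$. The $v_i$ generate $H_1(\Sigma)$ because $X$ is simply connected, so this difference is zero. Consequently
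$$\mathrm{Mod}(\Sigma)[\phi_\Sigma]\le\mathrm{Mod}(\Sigma)[\psi_s]=\Gamma,$$
and all these groups are equal.

Finally, the vanishing cycles form a nonempty $\Gamma$-invariant set of admissible curves. By the transitivity in (F1), they are all the admissible curves. This proves Theorem C. ∎

**Proof of Corollary D.** Since $b_2\ge2$, we can perturb and rescale $\omega$ so that $h=[\omega]$ is a primitive integral class not proportional to $K_X$. This does not change $K_X$.

In a basis of $H^2(X;\mathbb Z)$ beginning with $h$, write $K_X=(\kappa,K')$. Then $K'\neq0$; let $\mu$ be its divisibility. Choose $k\equiv1$ mod $\mu$ large, and choose $d\ge3$ with $d\equiv1-\kappa$ mod $\mu$. The class $K_X+kd\,h=(\kappa+kd,K')$ is primitive. Theorem C, applied to a Donaldson pencil in the class $kh$, gives a pencil with $r=1$. Its monodromy group is $\mathrm{Mod}(\Sigma)$. ∎
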